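\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Mod}{\mathit{Mod}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bt}{b^{(2)}}
\newcommand{\pin}{\partial_{\mathit{in}}}
\newcommand{\map}{\longrightarrow}

\begin{document}

\title{The $\ell^2$-homology of the Torelli group.}
\author{Claude}
\date{Autonomous unpublished manuscript}
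\maketitle

\begin{abstract}
Bestvina, Bux and Margalit proved in \cite{BBM} that the Torelli group of a closed surface of genus $g\geq 2$ has cohomological dimension $3g-5$. We compute all of its $\ell^2$-Betti numbers. They are zero except in degree $2g-3$, where the value is infinite. The same is true of the Johnson kernel and of every group between the two.
\end{abstract}

\section{Introduction}

Let $S_g$ be a closed oriented surface of genus $g\geq 2$ with fundamental group $\pi$. Write $\gamma_1\pi=\pi$, $\gamma_{k+1}\pi=[\pi,\gamma_k\pi]$ for the lower central series. The Torelli group and the Johnson kernel are the subgroups
\[\cI_g=\ker\big(\Mod(S_g)\to \mathrm{Sp}_{2g}(\bZ)\big),\qquad
\cK_g=\ker\big(\Mod(S_g)\to \mathrm{Out}(\pi/\gamma_3\pi)\big)\]
of the mapping class group. Mess \cite{Mess} showed that $\cI_2=\cK_2$ is free of infinite rank. In \cite{BBM} Bestvina, Bux and Margalit found that $\cI_g$ and $\cK_g$ have cohomological dimensions $3g-5$ and $2g-3$. By their work and that of Gaifullin \cite{Gaifullin}, the group $H_i(\cI_g;\bZ)$ is infinitely generated for $2g-3\leq i\leq 3g-5$.

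Cheeger and Gromov \cite{CheegerGromov} attached $\ell^2$-Betti numbers $\bt_i(K)\in[0,\infty]$ to every countable group $K$. Those of $\Mod(S_g)$ vanish outside degree $3g-3$, because moduli space is K\"ahler hyperbolic; see Gromov \cite{Gromov}, McMullen \cite{McMullen} and \cite[Appendix D]{Kida}. That argument concerns quotients of Teichm\"uller space of finite volume, and so it does not apply to $\cI_g$. Looijenga \cite{Looijenga} proved that the complex of separating curves is $(g-3)$-connected. The stabilizers of its simplices in $\cI_g$ have infinite center, which gives $\bt_i(\cI_g)=0$ for $i\leq g-2$. To our knowledge the degrees from $g-1$ to $3g-5$ have remained undetermined for $g\geq 3$.

For the Torelli subgroup of $\mathrm{Out}(F_n)$, Gaboriau and No\^us \cite{GaboriauNous} proved that the $\ell^2$-Betti number in the cohomological dimension is not zero. We determine every degree in the case of surfaces, and the outcome is different.

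\subsection{Main result and examples}

\begin{theorem}\label{thm:main}
Let $g\geq 2$ and let $K$ be any group with $\cK_g\subset K\subset \cI_g$. Then
\[\bt_i(K)=\begin{cases}\infty & i=2g-3\\ 0& i\neq 2g-3.\end{cases}\]
\end{theorem}

The vanishing in high degrees needs no lower bound on $K$.

\begin{theorem}\label{thm:subgroups}
Every subgroup $K$ of $\cI_g$ has $\bt_i(K)=0$ for $i>2g-3$.
\end{theorem}

Both results will follow from theorem \ref{thm:general}, which allows punctures and several components. The vanishing in low degrees rests on a statement in genus zero. Let $G_p$ be the pure mapping class group of the sphere with $p\geq 3$ punctures.

\begin{theorem}\label{thm:planar}
We have $\bt_i(\gamma_3G_p)=0$ for $i\neq p-3$.
\end{theorem}

\begin{example}
In genus two, theorem \ref{thm:main} gives $\bt_1(\cI_2)=\infty$ and nothing else, as it must for a free group of infinite rank. In genus three the cohomological dimension is four, and both $H_3(\cI_3;\bZ)$ and $H_4(\cI_3;\bZ)$ are infinitely generated. Only the first of these two degrees is seen by $\ell^2$-homology:
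\[\bt_2(\cI_3)=0\qquad \bt_3(\cI_3)=\infty\qquad \bt_4(\cI_3)=0.\]
\end{example}

\begin{example}
Cut $S_g$ along $g$ curves to obtain a sphere with $2g$ holes. The stabilizer of these curves in $\cI_g$ is a subgroup of $G_{2g}$ which contains the commutator subgroup. The group $G_{2g}$ is an iterated extension of $2g-3$ free groups, and this accounts for the degree in theorem \ref{thm:main}.
\end{example}

\begin{example}
The pure braid group $P_n\cong G_{n+1}\times\bZ$ has infinite center, so all its $\ell^2$-Betti numbers vanish. Its commutator subgroup is $\gamma_2G_{n+1}$. By theorem \ref{thm:general}, $\bt_i([P_n,P_n])$ is nonzero exactly when $i=n-2$.
\end{example}

\begin{example}
Take a connected surface of genus $g$ with $p$ punctures and negative Euler characteristic. Consider the pure mapping classes which act trivially on the homology of the closed surface. By lemma \ref{lem:large} and theorem \ref{thm:general}, this group has a nonzero $\ell^2$-Betti number exactly in degree $2g-3+p$.
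\end{example}

\begin{remark}
Measure equivalent groups have proportional $\ell^2$-Betti numbers \cite[Th\'eor\`eme 6.3]{Gaboriau}. Hence no countable group which is measure equivalent to $\cI_g$ or to $\cK_g$ has a classifying space with finite $(2g-3)$-skeleton.
\end{remark}

\subsection{Conjectures}

The groups $\cI_g$ and $\cK_g$ are the first two terms of the Johnson filtration. We expect the other terms to behave in the same way.

\begin{conjecture}
For every $k\geq 2$, the kernel of $\Mod(S_g)\to\mathrm{Out}(\pi/\gamma_k\pi)$ has the $\ell^2$-Betti numbers of theorem \ref{thm:main}.
\end{conjecture}

Theorem \ref{thm:main} covers $k=2$ and $k=3$, and theorem \ref{thm:subgroups} covers the degrees above $2g-3$ for all $k$. The missing ingredient is theorem \ref{thm:planar} for $\gamma_kG_p$. We do not prove it for $k\geq 4$, since our argument uses that $\gamma_2G_p$ is central modulo $\gamma_3G_p$.

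\subsection{Tools and methods}

One step of the proof resembles Godin's construction of the higher string operations \cite{Godin}. She replaces a cobordism with positive boundary by an admissible fat graph, in which the incoming circles are embedded and disjoint. She then collapses onto the part of the graph outside these circles. The resulting shift in degree is governed by the Euler characteristic, and it is compatible with families and with gluing. We apply a similar collapse to local systems instead of mapping spaces.

Section \ref{sec:cobordisms} collects the surface topology. The main tool there is the complex of cycles of \cite{BBM}, whose cells describe $S_g$ as a gluing of cobordisms with positive boundary.

Section \ref{sec:collapse} constructs the collapse for planar surfaces. If the incoming circles carry negligible homology, then only the extra edges of the graph remain, and each puncture raises the degree by one. The result is a version, modulo a class of modules, of the familiar nonresonance theorems for arrangements \cite{ESV,DJL}.

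For the group $G_p$ itself every Dehn twist makes its circle negligible. The difficulty with $\gamma_3G_p$ is that it contains no power of any Dehn twist. We therefore examine one simple module $Y$ at a time, and we let $Y$ decide which boundary circle is outgoing. In section \ref{sec:det} a determinant shows that two curves which separate the punctures in crossing ways cannot both be resonant for $Y$. Thus one outgoing circle is always enough. This argument descends from the proof that a generic quantum torus has no nonzero finite dimensional module \cite{McConnellPettit}. Dieudonn\'e determinants over Malcev--Neumann rings have been used for other purposes by Kielak \cite{Kielak}.

Section \ref{sec:gluing} glues the planar pieces. The count of dimensions there is the one that \cite{BBM} make for the cohomological dimension of $\cK_g$. The facts about $\ell^2$-Betti numbers that we quote are stated in the appendix.

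\section{Surfaces and cobordisms}\label{sec:cobordisms}

This section describes two contractible complexes which will reduce any surface to planar ones. It also isolates the property of $\cK_g$ that we need.

\subsection{Cutting surfaces}

A \emph{surface} $S$ will be a closed oriented surface $\bar S$, possibly disconnected, from which finitely many points have been removed. Every component of $S$ is required to have negative Euler characteristic. The \emph{genus} of $S$ is the sum of the genera of its components, and $S$ is \emph{planar} if this is zero. Let $\Mod(S)$ be the product of the pure mapping class groups of the components. Let $\cI(S)\subset\Mod(S)$ be the subgroup acting trivially on $H_1(\bar S)$, and set
\[d(S)=-\chi(S)-|\pi_0S|.\]
Thus $d(S_g)=2g-3$, and a sphere with $p$ punctures has $d=p-3$.

A \emph{curve} is an isotopy class of simple closed curves which bound neither a disk nor a once-punctured disk. A \emph{multicurve} $M$ is a possibly empty set of curves with disjoint representatives. Its complement $S_M$ is again a surface. We put
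\[e(M)=|\pi_0S_M|-|\pi_0S|,\qquad\text{so that}\qquad d(S_M)=d(S)-e(M).\]
Let $\Mod(S)_M$ be the subgroup which preserves each curve of $M$ together with its orientations. Cutting gives a central extension
\begin{equation}\label{eq:cut}
1\map \bZ^M\map \Mod(S)_M\map \Mod(S_M)\map 1
\end{equation}
whose kernel is generated by the Dehn twists $t_c$ for $c\in M$; see \cite[Chapter 3]{FarbMargalit}. For a subgroup $K\subset\Mod(S)$ we write $K_M=K\cap\Mod(S)_M$, and we let $K^M$ be the image of $K_M$ in $\Mod(S_M)$.

\begin{lemma}\label{lem:cut}
If $K\subset\cI(S)$ then $K^M\subset\cI(S_M)$. If moreover $e(M)=0$, then $K_M\to K^M$ is an isomorphism.
\end{lemma}
\begin{proof}
Let $A\subset H_1(\bar S;\bQ)$ be the span of the curves of $M$. The first claim follows from the equivariant isomorphism $H_1(\overline{S_M};\bQ)\cong A^\perp/A$. If $e(M)=0$, the classes of these curves are linearly independent. The product $\prod t_c^{n_c}$ acts on homology by $x\mapsto x+\sum n_c\langle x,c\rangle c$, which is then the identity only if every $n_c$ is zero.
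\end{proof}

\subsection{Adding a puncture}\label{sub:tree}

Let $S$ be connected and let $S^+$ be obtained from it by removing one more point. The Birman exact sequence \cite[Chapter 4]{FarbMargalit} reads
\begin{equation}\label{eq:birman}
1\map \pi_1S\map \Mod(S^+)\map \Mod(S)\map 1.
\end{equation}
A simple loop around a puncture of $S$ goes to $t_c^{\pm1}$, where $c$ encloses that puncture and the new one. By \eqref{eq:birman}, the group $G_p$ is an iterated extension of free groups of ranks $2,\ldots,p-2$. It has a finite classifying space of dimension $p-3$ and Euler characteristic $\pm(p-3)!$.

For a nonempty multicurve $M$ on $S$, define a graph $T_M$ as follows. A vertex is a multicurve on $S^+$ which is mapped bijectively to $M$ when the new puncture is filled in. An edge is a multicurve on $S^+$ with $|M|+1$ curves which is mapped onto $M$. Two curves of an edge bound an annulus containing the new puncture, and we obtain the endpoints of the edge by deleting one or the other.

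\begin{theorem}[Kent, Leininger, Schleimer {\cite[Section 7]{KLS}}]\label{thm:tree}
The graph $T_M$ is a tree. It is the tree dual to the preimage of $M$ in the universal cover of $S$.
\end{theorem}

The preimage of $\Mod(S)_M$ in $\Mod(S^+)$ acts on $T_M$. It preserves the sides of each curve, so it acts without inversions, and the stabilizer of a vertex or edge $M'$ is $\Mod(S^+)_{M'}$. Counting complementary components gives
\begin{equation}\label{eq:e}
e(M')=\begin{cases} e(M)& \text{if $M'$ is a vertex}\\ e(M)+1&\text{if $M'$ is an edge.}\end{cases}
\end{equation}

\subsection{Decompositions into cobordisms}

Fix $g\geq2$ and a primitive class $x\in H_1(S_g;\bZ)$. A \emph{basic cycle} is a combination, with positive coefficients, of disjoint oriented curves with linearly independent homology classes, which represents $x$. Consider the oriented multicurves $M$ which are unions of supports of basic cycles and which carry no nonzero null-homologous cycle with nonnegative coefficients. The last condition implies that each component of the complement of $M$ is a cobordism with both incoming and outgoing boundary.

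The nonnegative cycles on such an $M$ which represent $x$ form a polytope $P_M$. These polytopes are the cells of the \emph{complex of cycles} $\cB_x$. Its vertices are the basic cycles.

\begin{theorem}[Bestvina, Bux, Margalit \cite{BBM}]\label{thm:cycles}
The complex $\cB_x$ is contractible and $\dim P_M=e(M)$. The group $\cI_g$ acts on it cellularly, and the stabilizer of $P_M$ is $(\cI_g)_M$, which fixes $P_M$ pointwise.
\end{theorem}

See also \cite{HatcherMargalit,Gaifullin} for this formulation. The statement about stabilizers comes from Ivanov's theorem \cite{Ivanov} that an element of $\cI_g$ which preserves a multicurve preserves each of its curves. Note that every $M$ which indexes a cell is nonempty and consists of nonseparating curves.

\subsection{Large subgroups}

\begin{definition}
A subgroup $K\subset\Mod(S)$ is \emph{large} if $K^M$ contains $\gamma_3\Mod(S_M)$ for every multicurve $M$ such that $S_M$ is planar.
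\end{definition}

A group containing a large subgroup is large. If $S$ is planar, then $K$ is large exactly when it contains $\gamma_3\Mod(S)$. If $K$ is large then so is $K^M$ for every multicurve $M$, because $(K^M)^{M'}$ contains $K^{M\cup M'}$ for any multicurve $M'$ on $S_M$.

\begin{lemma}\label{lem:large}
The subgroups $\cI(S)\subset\Mod(S)$ and $\cK_g\subset\Mod(S_g)$ are large.
\end{lemma}
\begin{proof}
Let $S_M$ be planar. By \eqref{eq:cut}, it is enough to show that the subgroup in question contains $\gamma_3(\Mod(S)_M)$. The curves of $M$ span a Lagrangian $A\subset H_1(\bar S;\bQ)$. The group $\Mod(S)_M$ acts trivially on $A$, and hence on the quotient by $A$. Its image in the symplectic group is therefore abelian, which settles the case of $\cI(S)$.

For $\cK_g$ we repeat the standard comparison between pure braids and the Johnson filtration; compare \cite{Levine}. The dual graph of $M$ has first Betti number $g$. The curves outside a spanning tree cut $S_g$ into a compact sphere $\Sigma$ with $2g$ holes. Let $P$ be the mapping class group of $\Sigma$ relative to its boundary. The image of $P$ in $\Mod(S_g)$ contains $\Mod(S_g)_M$, so we must show that $\gamma_3P$ maps into $\cK_g$.

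Choose points $x_0,\ldots,x_{2g-1}$, one on each boundary circle $\partial_i$, which match under the gluing. Choose paths $\alpha_i$ from $x_0$ to $x_i$. The group $\Phi=\pi_1(\Sigma,x_0)$ is generated by the loops $y_i=\alpha_i\partial_i\alpha_i^{-1}$. For $\varphi\in P$ put $\lambda_i(\varphi)=\varphi(\alpha_i)\alpha_i^{-1}\in\Phi$. Then
\[\varphi(y_i)=\lambda_i(\varphi)\,y_i\,\lambda_i(\varphi)^{-1}\qquad
\lambda_i(\varphi\psi)=\varphi(\lambda_i(\psi))\,\lambda_i(\varphi).\]
Let $P(k)$ be the subgroup on which every $\lambda_i$ takes values in $\gamma_k\Phi$. By the first formula, $P(k)$ acts trivially on $\Phi/\gamma_{k+1}\Phi$. In particular $P=P(1)$ acts trivially on each $\gamma_k\Phi/\gamma_{k+1}\Phi$. For $\varphi\in P$ and $\psi\in P(k)$, the second formula now gives
\[\lambda_i(\varphi\psi)\equiv\lambda_i(\psi)\lambda_i(\varphi)\equiv\lambda_i(\varphi)\lambda_i(\psi)\equiv\lambda_i(\psi\varphi)\pmod{\gamma_{k+1}\Phi}.\]
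Writing $\varphi\psi=(\psi\varphi)\kappa$ and applying that formula again, we get $\kappa\in P(k+1)$. Hence $\gamma_kP\subset P(k)$ for all $k$. The group $\pi=\pi_1S_g$ is generated by the image of $\Phi$ and by the loops $\alpha_i\alpha_j^{-1}$ for which $x_i$ is glued to $x_j$. So $P(3)$ acts trivially on $\pi/\gamma_3\pi$.
\end{proof}

\section{Collapsing the incoming boundary}\label{sec:collapse}

Here we show that the homology of $G_p$ lies in degree $p-3$, up to negligible modules, provided that enough Dehn twists are nonresonant. We begin with a single graph and then let the surface vary.

\subsection{Negligible modules}

Fix a ring $R$ and a simple right $R$-module $Y$. Call a right $R$-module \emph{negligible} if it has no subquotient isomorphic to $Y$. Negligible modules are closed under subquotients. They are closed under extensions because $Y$ is simple. They are closed under arbitrary direct sums because $Y$ is cyclic, so that if it is a subquotient of a direct sum then it is one of a finite subsum. A map is an \emph{equivalence} if its kernel and its cokernel are negligible.

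By a $\Gamma$-module we mean in this section a $(\bZ\Gamma,R)$-bimodule $V$. The groups $H_i(\Gamma;V)$ are then right $R$-modules. The bar complex shows that they are negligible whenever $V$ is. An element $t\in\Gamma$ is \emph{nonresonant} on $V$ if $t-1:V\to V$ is an equivalence.

\begin{lemma}\label{lem:central}
If $\Gamma$ has a central element $t$ of infinite order which is nonresonant on $V$, then $H_*(\Gamma;V)$ is negligible.
\end{lemma}
\begin{proof}
The homology of $\langle t\rangle$ consists of the kernel and the cokernel of $t-1$. Apply the Hochschild--Serre spectral sequence of $\langle t\rangle\subset\Gamma$.
\end{proof}

\subsection{The collapse for one graph}

\begin{lemma}\label{lem:collapse}
Let $\Sigma$ be a compact connected cobordism with nonempty incoming and nonempty outgoing boundary. Let $V$ be a $\pi_1\Sigma$-module on which every incoming circle is nonresonant. Then the collapse
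\[H_*(\Sigma;V)\map H_*(\Sigma,\pin\Sigma;V)\]
is an equivalence, and its target is $V^{\oplus(-\chi(\Sigma))}$ placed in degree one.
\end{lemma}
\begin{proof}
By hypothesis $H_*(\pin\Sigma;V)$ is negligible, which gives the first claim. Since there is some outgoing boundary, $\Sigma$ deformation retracts onto a graph containing $\pin\Sigma$; this is an admissible fat graph as in \cite{Godin}. After contracting a forest, we may assume that all its vertices lie on the incoming circles. The relative cellular chain complex then consists of one copy of $V$ for each of the $-\chi(\Sigma)$ extra edges.
\end{proof}

\subsection{The collapse over moduli space}

A \emph{split} of $\{1,\ldots,p\}$ is an unordered partition into two sets with at least two elements each. Every curve on the sphere with $p$ punctures determines a split. Two splits \emph{cross} if each part of one meets each part of the other.

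\begin{proposition}\label{prop:collapse}
Let $\cF$ be a set of splits of $\{1,\ldots,p\}$, no two of which cross. Let $V$ be a $G_p$-module on which $t_c$ is nonresonant for every curve $c$ whose split is not in $\cF$. Then $H_i(G_p;V)$ is negligible for $i\neq p-3$.
\end{proposition}
\begin{proof}
The group $G_3$ is trivial. We take $p\geq4$ and argue by induction, using the sequence
\[1\map\Pi\map G_p\map G_{p-1}\map1\]
of \eqref{eq:birman}. Here $\Pi$ is the fundamental group of a compact sphere $\Sigma$ with $p-1$ holes.

\medskip\noindent\underline{\emph{Choice of the outgoing circle.}}
The $j$th boundary circle of $\Sigma$ acts as $t_c^{\pm1}$ for a curve $c$ whose split has $\{j,p\}$ as one part. These $p-1$ splits cross each other, so at most one lies in $\cF$. Declare the corresponding circle outgoing, or an arbitrary circle if there is none, and declare the others incoming. By lemma \ref{lem:collapse}, $H_q(\Pi;V)$ is negligible for $q\neq1$. Let $V'$ be the $G_{p-1}$-module $H_1(\Pi;V)$.

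\medskip\noindent\underline{\emph{Nonresonance on $V'$.}}
Let $\cF'$ consist of those splits of $\{1,\ldots,p-1\}$ which arise from a member of $\cF$ by deleting $p$. No two of them cross. Take a curve $c$ on the sphere with $p-1$ punctures whose split is not in $\cF'$, and let $\Gamma\subset G_p$ be the preimage of $\langle t_c\rangle$. It acts on the tree $T_{\{c\}}$ of theorem \ref{thm:tree}.

Let $c'$ be a curve belonging to a vertex or an edge of this tree. The twist $t_{c'}$ maps to $t_c$, so it lies in $\Gamma$, and it is central in the stabilizer of that vertex or edge. The split of $c'$ is not in $\cF$, so $t_{c'}$ is nonresonant on $V$. By lemma \ref{lem:central}, every stabilizer has negligible homology with coefficients in $V$. The Mayer--Vietoris sequence of the tree shows that $H_*(\Gamma;V)$ is negligible. From the Wang sequence
\[H_2(\Gamma;V)\map V'\xrightarrow{\ t_c-1\ }V'\map H_1(\Gamma;V)\]
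we conclude that $t_c$ is nonresonant on $V'$.

\medskip\noindent\underline{\emph{The induction.}}
The hypothesis thus holds for $\cF'$ and $V'$, so $H_i(G_{p-1};V')$ is negligible for $i\neq p-4$. In the Hochschild--Serre spectral sequence, the term $H_i(G_{p-1};H_q(\Pi;V))$ is therefore negligible unless $(i,q)=(p-4,1)$.
\end{proof}

\section{Determinants and crossing curves}\label{sec:det}

To deduce theorem \ref{thm:planar} from proposition \ref{prop:collapse}, we need a ring $R$ which computes the $\ell^2$-homology of $\gamma_3G_p$. We also need to know that the resonant curves of a simple $R$-module do not cross.

\subsection{The coefficient ring}

Fix $p\geq4$ and write
\[G=G_p\qquad G'=\gamma_2G\qquad N=\gamma_3G.\]
By Falk and Randell \cite{FalkRandell}, the lower central series of $P_{p-1}\cong G\times\bZ$ has free abelian quotients and trivial intersection. The same then holds for $G$, and so $G$ has a total order invariant under left and right multiplication. Let $\bC((G))$ be the corresponding Malcev--Neumann division ring. For a subgroup $H\subset G$, let $\cD_H\subset\bC((H))$ be the division subring generated by $\bC H$, as in section \ref{app:division}.

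For $N\subset H\subset G$, consider the subring
\[R_H=\bigoplus_{hN\in H/N}h\,\cD_N\subset\bC((G)).\]
The sum is direct because its terms are supported on different cosets. The group $H/N$ is finitely generated, torsion-free and nilpotent, so $R_H$ is an iterated skew Laurent polynomial ring over $\cD_N$. It is therefore a Noetherian domain, and $\cD_H$ is its Ore division ring of fractions. We set
\[R=R_G\qquad \Lambda=R_{G'}.\]
As a left $G$-module, $R=\bZ G\otimes_{\bZ N}\cD_N$. Shapiro's lemma and proposition \ref{prop:division} give
\begin{equation}\label{eq:shapiro}
\bt_i(N)=\dim_{\cD_N}H_i(N;\cD_N)=\dim_{\cD_N}H_i(G;R).
\end{equation}

\begin{definition}
Let $a\in G$. A right $R$-module $Y$ is \emph{finite along $a$} if $yR_{\langle a\rangle G'}$ is a finitely generated $\Lambda$-module for every $y\in Y$.
\end{definition}

\begin{lemma}\label{lem:finite}
Every subquotient of $R/(a-1)R$ is finite along $a$.
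\end{lemma}
\begin{proof}
The property passes to submodules and to quotients, so we only consider $R/(a-1)R$. For $h\in G$, the class $[h]$ in this module is fixed by $h^{-1}ah$. Since $\langle h^{-1}ah\rangle G'=\langle a\rangle G'$, the cyclic $\Lambda$-module $[h]\Lambda$ is stable under $R_{\langle a\rangle G'}$. Every element lies in a finite sum of such modules, and $\Lambda$ is Noetherian.
\end{proof}

\subsection{The determinant}

\begin{lemma}\label{lem:det}
Let $L\subset H$ be subgroups of $G$ with $L$ normal in $H$. Let $U$ be a nonzero finite dimensional right vector space over $\cD_L$. Suppose that $H$ acts additively on $U$ from the right, that
\[(u\lambda)h=(uh)(h^{-1}\lambda h)\qquad u\in U,\ \lambda\in\cD_L,\ h\in H,\]
and that each element of $L$ acts as the corresponding scalar. Then every homomorphism $\nu:L\to\bZ$ which is invariant under conjugation by $H$ vanishes on $L\cap[H,H]$.
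\end{lemma}
\begin{proof}
Sending a nonzero series to the least element of its support gives a homomorphism $\cD_L^\times\to L$. It is the identity on $L$, and it commutes with conjugation by $H$ because the order is invariant. Compose it with $\nu$ and with the Dieudonn\'e determinant. With $m=\dim U$, we get a homomorphism
\[\hat\nu:\mathrm{GL}_m(\cD_L)\map\bZ\]
which is unchanged when all entries of a matrix are conjugated by one element of $H$.

Choose a basis $u_1,\ldots,u_m$ and write $u_ih=\sum_ju_jA_{ji}(h)$. The matrices $A(h)$ are invertible and satisfy
\[A(hk)=A(k)\cdot\big(k^{-1}A(h)k\big).\]
Hence $h\mapsto\hat\nu(A(h))$ is a homomorphism $H\to\bZ$, and it vanishes on $[H,H]$. For $l\in L$ the matrix $A(l)$ is $l$ times the identity, so $\hat\nu(A(l))=m\,\nu(l)$.
\end{proof}

\subsection{Resonant curves do not cross}

\begin{proposition}\label{prop:cross}
Let $a$ and $b$ be the Dehn twists about two curves whose splits cross. A right $R$-module which is finite along both $a$ and $b$ is zero.
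\end{proposition}
\begin{proof}
Suppose that such a module has an element $y\neq0$. Put $H=\langle a,b\rangle G'$ and $W=yR_H$. As $G/G'$ is abelian, $R_H$ is spanned by products of an element of $R_{\langle a\rangle G'}$ with an element of $R_{\langle b\rangle G'}$. Using finiteness along $a$ and then along $b$, we see that $W$ is finitely generated over $\Lambda$.

\medskip\noindent\underline{\emph{A basis of $G'/N$.}}
Keep one puncture from each of the four intersections of the two splits, and fill in the others. This gives a homomorphism
\[f:G\map F=G_4\]
to a free group of rank two. The abelianization of $F$ is generated by three classes of Dehn twists, one for each split, subject to the lantern relation that their sum is zero. The elements $f(a)$ and $f(b)$ are twists with different splits, so they form a basis of the abelianization. Let $z_1=[a,b]$. Then $f(z_1)$ generates $\gamma_2F/\gamma_3F\cong\bZ$, and $f([a,z_1])$ is nonzero in $\gamma_3F/\gamma_4F\cong\bZ^2$. Choose $z_2,\ldots,z_r\in G'$ which give a basis of the kernel of $G'/N\to\gamma_2F/\gamma_3F$. Then $z_1,\ldots,z_r$ give a basis of $G'/N$.

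\medskip\noindent\underline{\emph{Localization.}}
For $B\subset\{z_1,\ldots,z_r\}$, let $L_B$ be the group generated by $N$ and $B$. It is normal in $G$ because $G'/N$ is central in $G/N$. Set
\[W_B=W\otimes_{R_{L_B}}\cD_{L_B}.\]
Since $W_\emptyset=W\neq0$, there is a maximal $B$ with $W_B\neq0$. Write $L=L_B$ and $U=W_B$. The formula $(w\otimes\lambda)h=wh\otimes h^{-1}\lambda h$ defines an action of $H$ on $U$ which is semilinear and in which $L$ acts by scalars, as lemma \ref{lem:det} requires.

We check that $U$ is finite dimensional over $\cD_L$. Let $z_j\notin B$ and $w\in W$. By maximality $W_{B\cup\{z_j\}}=0$, so $w$ is annihilated by a nonzero element $\sum_kz_j^k\rho_k$ with $\rho_k\in R_L$. This is a nontrivial linear relation among the vectors $(w\otimes1)z_j^k$. Its translates by the powers of $z_j$ show that these vectors, for all $k\in\bZ$, span a finite dimensional space. The vectors $w\otimes1$ span $U$. Hence every finite dimensional subspace of $U$ lies in a finite dimensional subspace stable under $\langle z_j\rangle$.

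Start with the span of a finite set of $\Lambda$-generators of $W$, and enlarge it in this way once for each $z_j\notin B$, in order. Every element of $G'$ is an ordered product of powers of these $z_j$ followed by an element of $L$. So the final subspace is all of $U$.

\medskip\noindent\underline{\emph{The contradiction.}}
If $z_1\in B$, let $\nu:L\to\gamma_2F/\gamma_3F\cong\bZ$ be induced by $f$. It is invariant under conjugation by $G$, and it is nonzero on $z_1\in L\cap[H,H]$.

If $z_1\notin B$, then $f(L)\subset\gamma_3F$. The element $[a,z_1]$ lies in $N\cap[H,H]$ and has nonzero image in $\gamma_3F/\gamma_4F$. Let $\nu$ be the composite of $L\to\gamma_3F/\gamma_4F$ with a homomorphism to $\bZ$ which is nonzero on that image. This $\nu$ is again invariant under conjugation by $G$.

Both cases contradict lemma \ref{lem:det}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:planar}]
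There is nothing to prove for $p=3$. Let $p\geq4$ and $i\neq p-3$. By \eqref{eq:shapiro} we must show that $H_i(G;R)=0$. If not, this right $R$-module has a simple subquotient $Y$, which we use to define negligible modules.

Let $\cF$ be the set of splits of those curves $c$ for which $Y$ is a subquotient of $R/(t_c-1)R$. By lemma \ref{lem:finite} and proposition \ref{prop:cross}, no two members of $\cF$ cross. Suppose that the split of $c$ is not in $\cF$. Then left multiplication by $t_c-1$ on $R$ has negligible cokernel, and it is injective because $R$ is a domain. So proposition \ref{prop:collapse} applies to $V=R$ and shows that $H_i(G;R)$ is negligible. This contradicts the choice of $Y$.
\end{proof}

\section{Gluing the planar pieces}\label{sec:gluing}

It remains to pass from genus zero to arbitrary genus. Each additional piece in a decomposition lowers $d$ by one and raises the dimension of the corresponding cell by one. All decompositions therefore contribute in the same degree.

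\begin{theorem}\label{thm:general}
Let $S$ be a surface, let $d=d(S)$ and let $K\subset\cI(S)$ be a subgroup.
\begin{enumerate}
\item We have $\bt_i(K)=0$ for $i>d$.
\item If $K$ is large, then also $\bt_i(K)=0$ for $i<d$, and $\bt_d(K)\geq1$.
\end{enumerate}
\end{theorem}
\begin{proof}
We use induction on the genus of $S$, together with properties (a)--(d) of section \ref{app:betti}.

\medskip\noindent\underline{\emph{Planar surfaces.}}
Here $\Mod(S)=\prod_vG_{p_v}$ and $d=\sum_v(p_v-3)$. The cohomological dimension of $K$ is at most $d$, which gives the first statement.

Let $K$ be large. It then contains $\prod_v\gamma_3G_{p_v}$ as a normal subgroup. By theorem \ref{thm:planar}, the K\"unneth formula (c) and property (a), we get $\bt_i(K)=0$ for $i<d$. Suppose that $\bt_d(K)$ were zero as well. Each group in the chain
\[K\subset K\cdot\gamma_2\Mod(S)\subset\Mod(S)\]
is normal in the next, so by (a) all $\ell^2$-Betti numbers of $\Mod(S)$ would vanish. This contradicts (d), since $\Mod(S)$ has Euler characteristic $\pm\prod_v(p_v-3)!$. Finally $K$ has a bi-invariant order, so $\bt_d(K)$ is an integer or infinite by proposition \ref{prop:division}. Hence $\bt_d(K)\geq1$.

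\medskip\noindent\underline{\emph{Stabilizers of multicurves.}}
Now let $S$ have a component of genus $h\geq1$ with $p$ punctures. Let $C_j$ be this component with all but its first $j$ punctures filled in. We allow $0\leq j\leq p$ if $h\geq2$, and $1\leq j\leq p$ if $h=1$. For a multicurve $M$ on $C_j$, let $K[M]$ be the preimage of $\Mod(C_j)_M$ under $K\to\Mod(C_j)$. We claim that the following holds whenever $M$ contains a nonseparating curve.
\begin{itemize}
\item[$(*)$] The number $\bt_i(K[M])$ is zero for $i>d-e(M)$. If $K$ is large, it is also zero for $i<d-e(M)$. If $K$ is large and $e(M)=0$, then $\bt_d(K[M])\geq1$.
\end{itemize}

Take first $j=p$, so that $K[M]=K_M$. If $K_M\to K^M$ is not injective, then by \eqref{eq:cut} the group $K_M$ has an infinite central subgroup, and all its $\ell^2$-Betti numbers vanish by (b). In this case $e(M)\neq0$ by lemma \ref{lem:cut}, so $(*)$ holds. Otherwise $K_M\cong K^M\subset\cI(S_M)$. The surface $S_M$ has smaller genus, $d(S_M)=d-e(M)$, and $K^M$ is large if $K$ is. So $(*)$ follows from the induction on the genus.

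Next let $j<p$ and assume $(*)$ on $C_{j+1}$. For $M$ on $C_j$, the group $K[M]$ acts on the tree $T_M$ of section \ref{sub:tree}. The stabilizer of a cell $M'$ is $K[M']$, and $M'$ contains a nonseparating curve. If this cell has dimension $k$, then by \eqref{eq:e}
\[k+\big(d-e(M')\big)=d-e(M).\]
Lemma \ref{lem:sum} now gives both vanishing statements of $(*)$ for $M$. When $K$ is large and $e(M)=0$, it also expresses $\bt_d(K[M])$ as a sum to which every orbit of vertices contributes at least one. This proves the claim.

\medskip\noindent\underline{\emph{The sum over all decompositions.}}
If $h=1$, then $\Mod(C_1)\cong\mathrm{SL}_2(\bZ)$ acts faithfully on homology, so $K$ maps trivially to it. Hence $K=K[\{c\}]$ for a nonseparating curve $c$ on $C_1$, and $(*)$ is the theorem.

If $h\geq2$, then $K$ acts on the complex of cycles $\cB_x$ of $C_0$ through the Torelli group. By theorem \ref{thm:cycles}, this complex is contractible, and the cell $P_M$ has dimension $e(M)$ and stabilizer $K[M]$. Both vanishing statements follow from $(*)$ and lemma \ref{lem:sum}. For large $K$ we also get
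\begin{equation}\label{eq:sum}
\bt_d(K)=\sum_{[M]}\bt_{d-e(M)}(K[M]),
\end{equation}
where the sum runs over the $K$-orbits of cells. By $(*)$, each orbit of vertices contributes at least one.
\end{proof}

\begin{proof}[Proof of theorems \ref{thm:main} and \ref{thm:subgroups}]
Apply theorem \ref{thm:general} to $S_g$, for which $d=2g-3$. Its first statement is theorem \ref{thm:subgroups}. A group $K$ between $\cK_g$ and $\cI_g$ is large by lemma \ref{lem:large}, which gives the vanishing in theorem \ref{thm:main}.

By \eqref{eq:sum}, we only have to find infinitely many $K$-orbits of vertices in $\cB_x$. Choose a class $y$ so that $x$ and $y$ form a basis of an isotropic summand of $H_1(S_g;\bZ)$. For each $m\in\bZ$, the classes $y+mx$ and $(1-m)x-y$ form another basis of this summand. Since $\Mod(S_g)\to\mathrm{Sp}_{2g}(\bZ)$ is onto, they are represented by two disjoint oriented curves. The sum of these curves is a basic cycle. The group $K$ preserves homology classes, so these vertices lie in infinitely many orbits.
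\end{proof}

\appendix
\section{$\ell^2$-Betti numbers}

\subsection{General properties}\label{app:betti}

For a countable group $K$ with group von Neumann algebra $\cN K$, we have $\bt_i(K)=\dim_{\cN K}H_i(K;\cN K)$. The dimension function is defined on all $\cN K$-modules and is additive on exact sequences and on arbitrary direct sums \cite[Theorem 6.7]{Luck}. We use the following facts, which are in \cite[Theorems 1.35, 6.54 and 7.2]{Luck}.
\begin{itemize}
\item[(a)] If $N$ is normal in $K$ and $\bt_i(N)=0$ for all $i\leq m$, then $\bt_i(K)=0$ for all $i\leq m$.
\item[(b)] If $K$ has an infinite amenable normal subgroup, then $\bt_i(K)=0$ for all $i$.
\item[(c)] We have $\bt_n(K\times K')=\sum_{i+j=n}\bt_i(K)\bt_j(K')$, where $0\cdot\infty=0$.
\item[(d)] If $K$ has a finite classifying space, then $\sum_i(-1)^i\bt_i(K)=\chi(K)$.
\end{itemize}

\begin{lemma}\label{lem:sum}
Let $K$ act cellularly on a contractible CW complex, and suppose that the stabilizer $K_\sigma$ of each cell $\sigma$ fixes it pointwise. Then
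\[\bt_i(K)\leq\sum_{[\sigma]}\bt_{i-\dim\sigma}(K_\sigma),\]
the sum being over the orbits of cells. If the right hand side is zero for all $i\neq m$, then equality holds for $i=m$.
\end{lemma}
\begin{proof}
Consider the spectral sequence of equivariant homology \cite[Chapter VII]{Brown},
\[E^1_{k,l}=\bigoplus_{[\sigma],\ \dim\sigma=k}H_l(K_\sigma;\cN K)\Longrightarrow H_{k+l}(K;\cN K).\]
Induction from $\cN K_\sigma$ to $\cN K$ is exact and preserves dimension \cite[Theorem 6.29]{Luck}, so the summand of $\sigma$ has dimension $\bt_l(K_\sigma)$. This gives the inequality. Under the last hypothesis, every differential has a source or a target of dimension zero.
\end{proof}

\subsection{Ordered groups}\label{app:division}

Let $H$ be a countable group with a bi-invariant total order. The formal sums $\sum c_hh$ with complex coefficients and well-ordered support form a division ring $\bC((H))$ \cite{Neumann}. Let $\cD_H$ be the division subring generated by $\bC H$.

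\begin{proposition}\label{prop:division}
We have $\bt_i(H)=\dim_{\cD_H}H_i(H;\cD_H)$ for all $i$.
\end{proposition}
\begin{proof}
This is a combination of known results. A division ring generated by $\bC H$ is \emph{Hughes-free} if the following holds. For every finitely generated subgroup $H_0\subset H$, every surjection $H_0\to\bZ$ with kernel $H_1$ and every $t\in H_0$ mapping to a generator, the powers of $t$ are linearly independent over the division subring generated by $\bC H_1$. The ring $\cD_H$ is Hughes-free, as one sees by looking at supports.

The group $H$ is locally indicable. By Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JaikinLopez}, the division closure of $\bC H$ in the algebra $\mathcal UH$ of operators affiliated to $\cN H$ is a Hughes-free division ring. By the uniqueness theorem of Hughes \cite{Hughes}, it is isomorphic to $\cD_H$ over $\bC H$. Extension of scalars from $\cN H$ to $\mathcal UH$ is exact and preserves dimension \cite[Theorems 8.22 and 8.29]{Luck}. The same is true of the extension from the division ring $\cD_H$ to $\mathcal UH$. Both sides therefore equal $\dim_{\mathcal UH}H_i(H;\mathcal UH)$.
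\end{proof}

\end{document}
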